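\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\nn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Dispersive estimates for the Dirac-Coulomb equation]{Sharp dispersive and Strichartz estimates for the Dirac-Coulomb equation}
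\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a pointwise dispersive estimate for the $3$d Dirac-Coulomb flow, for every mass $m\geq0$ and every charge $0<|\nu|\leq1$, by comparing its spectral measure with that of the scalar Coulomb problem. As an application, we show that the Strichartz estimates with the scaling regularity, and with no angular average, hold exactly for the wave-admissible pairs $(p,q)$ such that $q<3/(1-\sqrt{1-\nu^2})$. For $m=0$ we also determine the exact range of the angularly averaged estimates.
\end{abstract}
\keywords{Dirac-Coulomb equation; dispersive estimates; Strichartz estimates; Coulomb wave functions}
\subjclass{35Q41}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the Cauchy problem
\begin{equation}\label{DC}
\begin{cases}
i\partial_tu=Hu,\qquad u:\R_t\times\R^3_x\to\C^4,\\
u(0,x)=u_0(x),
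\end{cases}
\qquad H=\D+m\beta-\frac{\nu}{|x|},
\end{equation}
where $\D=-i\alpha\cdot\nabla$, $m\geq0$ and, in terms of the Pauli matrices,
$$
\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad \beta=\begin{pmatrix}I_2&0\\0&-I_2\end{pmatrix}.
$$
We assume $0<|\nu|\leq1$, and $H$ is the distinguished self-adjoint realization (see \cite{ELS}). We denote by $P_c=1_{\{|E|>m\}}(H)$ the projection on its continuous subspace, which is the identity if $m=0$. We also set
$$
\gamma=\sqrt{1-\nu^2},\qquad q_\nu=\frac3{1-\gamma},\qquad w(x)=1+|x|^{\gamma-1}.
$$

The Coulomb potential scales like $\D$ and has long range, so the perturbative theory of \cite{DF,EGG} does not reach it. For $m=0$, Cacciafesta and S\'er\'e \cite{CS} proved local smoothing estimates. Cacciafesta, S\'er\'e and Zhang \cite{CSZ} then obtained uniform bounds on the generalized eigenfunctions, and deduced Strichartz estimates in the angularly averaged spaces $L^p_tL^q_{r^2dr}L^2_\omega$ for $|\nu|<\sqrt{15}/4$, $p\geq2$ and $4<q<q_\nu$. For the same charges, Danesi \cite{Dan} enlarged the range to $\frac1p+\frac2q<1$, $q<q_\nu$. For $m>0$, Cacciafesta, Danesi and S\'er\'e \cite{CDS} proved averaged estimates for $-\sqrt{15}/4<\nu<0$ and positive energies, that is, away from the threshold where the eigenvalues accumulate.

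These works treat each partial wave separately, so they control $L^p_tL^q_x$ norms only at the price of angular derivatives of the data. Estimates with no such loss are known for the $2$d Aharonov-Bohm field \cite{CDYZ1,CDYZ2}. As far as we know, neither they nor an $L^1\to L^\infty$ estimate were available for \eqref{DC}.

Here we sum the partial waves. The argument has four steps:
\begin{enumerate}
\item Write the spectral measure of $H$ as a main term, built from the scalar operator $-\Delta-2\nu E/|x|$, plus a remainder;
\item Bound the Coulomb wave functions uniformly for complex energy and complex angular momentum;
\item Sum the remainder absolutely, using a gain of $1/|k|$ in the $k$-th partial wave;
\item Estimate the main term through Hostler's closed formula.
\end{enumerate}
The outcome is the following

\begin{theorem}[Dispersive estimate]\label{disp}
Let $0<|\nu|\leq1$ and $m\geq0$. Let $N>0$ and let $I$ be an interval contained in $\{E:\ N/2\leq|E|\leq N,\ |E|>m\}$. Then for all $t\in\R$ and $x,y\neq0$
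\begin{equation}\label{dispest}
\big|[e^{-itH}1_I(H)](x,y)\big|\leq C\,\frac{N^3}{1+N|t|}\,w(Nx)\,w(Ny),
\end{equation}
where $C$ depends only on $\nu$.
\end{theorem}

\begin{remark}\label{remsharp}
By superposition, the same bound holds for $e^{-itH}\chi(H/N)P_c$ with $\chi\in C_c^\infty(\R\setminus\{0\})$. Even for such smooth cutoffs, neither the rate $|t|^{-1}$ nor the weight can be improved (see subsection \ref{opt}). This includes the case $m>0$, where the free flow decays like $|t|^{-3/2}$.
\end{remark}

The main application is the next result. The estimates are stated for Schwartz data and extend by density.

\begin{theorem}[Strichartz estimates]\label{str}
Let $0<|\nu|\leq1$, $m\geq0$, $p,q\in[2,\infty]$ and $s=\frac32-\frac1p-\frac3q$. The estimate
\begin{equation}\label{strest}
\|e^{-itH}P_cu_0\|_{L^p_t(\R;L^q_x(\R^3))}\leq C\|(m+|\nabla|)^su_0\|_{L^2}
\end{equation}
holds if and only if
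\begin{equation}\label{range}
\frac1p+\frac1q\leq\frac12\qquad\text{and}\qquad q<q_\nu .
\end{equation}
\end{theorem}

We also complete the picture for the norms used in \cite{CSZ,Dan}.

\begin{theorem}[Averaged estimates]\label{avg}
Let $m=0$ and let $\nu,p,q,s$ be as in Theorem \ref{str}. The estimate
\begin{equation}\label{avgest}
\|e^{-itH}u_0\|_{L^p_tL^q_{r^2dr}L^2_\omega}\leq C\|u_0\|_{\dot H^s}
\end{equation}
holds if and only if $q<q_\nu$ and either $\frac1p+\frac2q<1$ or $(p,q)=(\infty,2)$.
\end{theorem}

\begin{remark}
For $|\nu|<\sqrt{15}/4$, the sufficiency in Theorem \ref{avg} is due to Danesi \cite{Dan}. The remaining charges and the necessity are what we add. For $m>0$ the free flow satisfies further estimates, for Schr\"odinger-admissible pairs and with a larger $s$. We do not treat these, nor the averaged estimates of \cite{CDS}.
\end{remark}

\begin{remark}
Several ideas are borrowed. Replacing $\sqrt{k^2-\nu^2}$ by $|k|$ is the Furry-Sommerfeld-Maue approximation of the physics literature; for Green's functions it is discussed in \cite{Hos}. The reduction of the radial system to scalar Coulomb equations is classical \cite{MG}. Comparing non-integer with integer orders and summing the error absolutely is the method of \cite{FFFP} for the inverse-square potential. Finally, Gao, Jia and Zhang \cite{GJZ} recently used an integral representation due to Hostler to prove sharp decay for the Schr\"odinger equation with attractive Coulomb potential, and found the rate $|t|^{-1}$ caused by the threshold.
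\end{remark}

Section \ref{prel} contains the spectral theory and step (1). Steps (2)--(4) are carried out in section \ref{secdisp}. Theorems \ref{str} and \ref{avg} are proved in section \ref{secstr}.

\section{Preliminaries}\label{prel}

For $|E|>m$ we write
$$
\kappa=\sqrt{E^2-m^2},\qquad Z=\nu E,\qquad \eta=-Z/\kappa .
$$
We use polar coordinates $x=r\omega$, $y=r'\omega'$.

\subsection{Partial waves and the spectral measure}

Following \cite[Section 4.6]{Th}, we expand
$$
u(x)=\frac1r\sum_{k\in\Z^*}\sum_{\tau=1}^{2|k|}\Xi_{k,\tau}(\omega)U_{k,\tau}(r),\qquad U_{k,\tau}\in L^2((0,\infty),dr;\C^2).
$$
The two columns of the $4\times2$ matrix $\Xi_{k,\tau}$ are spherical spinors of degrees $l(k)$ and $l(-k)$, where $l(k)=|k+\frac12|-\frac12$. They satisfy $\sum_\tau|\Xi_{k,\tau}(\omega)|^2=|k|/\pi$. On $U_{k,\tau}$ the operator $H-E$ acts as $J(\partial_r-A/r-B)$, with
$$
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\quad A=\begin{pmatrix}-k&\nu\\-\nu&k\end{pmatrix},\quad B=\begin{pmatrix}0&E+m\\m-E&0\end{pmatrix}.
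$$
Setting $\gamma_k=\sqrt{k^2-\nu^2}$, we have
\begin{equation}\label{alg}
A^2=\gamma_k^2,\qquad B^2=-\kappa^2,\qquad AB+BA=-2Z .
\end{equation}

The solutions of $Y'=(A/r+B)Y$ that are bounded near $r=0$ form a line, and this is the boundary condition of the distinguished extension. Let
$$
\nn(X)=X^TJBX=(E-m)X_1^2+(E+m)X_2^2,
$$
and let $Y_k(E,r)$ be a real solution on that line such that $|\nn(Y_k)|\to\kappa$ as $r\to\infty$. On $\{|E|>m\}$ the radial operator has purely absolutely continuous spectrum, and it is diagonalized by the transform
$$
\widehat U(E)=\pi^{-1/2}\int_0^\infty Y_k(E,r)^TU(r)\,dr
$$
(see \cite[\S36]{LL}, and \cite{VGT} for all charges). So the spectral measure of $H$ has the density
\begin{equation}\label{dens}
\begin{gathered}
\varrho(E;x,y)=\frac{\sgn E}{\pi rr'}\sum_{k,\tau}\Xi_{k,\tau}(\omega)\,M_k\,\Xi_{k,\tau}(\omega')^*,\\
M_k=\sgn(E)\,Y_k(E,r)Y_k(E,r')^T .
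\end{gathered}
\end{equation}

\subsection{Coulomb wave functions and Hostler's formula}

Let $F_\ell,G_\ell$ be the standard Coulomb wave functions \cite[\S33.2]{NIST}, and set
$$
f=f_\ell(r)=\kappa^{-1/2}F_\ell(\eta,\kappa r),\qquad h_\pm(r)=\kappa^{-1/2}(G_\ell\pm iF_\ell)(\eta,\kappa r).
$$
These functions solve
\begin{equation}\label{ode}
f''+Qf=0,\qquad Q(r)=\kappa^2+\frac{2Z}r-\frac{\ell(\ell+1)}{r^2}.
\end{equation}
At infinity, $h_\pm$ behaves like a multiple of $r^{\mp i\eta}e^{\pm i\kappa r}$, and $f'^2+\kappa^2f^2\to\kappa$ for real parameters. At the origin $f_\ell=c_\ell r^{\ell+1}(1+O(r))$, where
\begin{equation}\label{cl}
c_\ell^2=\frac{4^\ell\kappa^{2\ell+1}e^{-\pi\eta}\,\Gamma(\ell+1+i\eta)\Gamma(\ell+1-i\eta)}{\Gamma(2\ell+2)^2}.
\end{equation}
We have $f=(h_+-h_-)/2i$ and $h_-h_+'-h_-'h_+=2i$. With $g_\pm=h_\pm'/h_\pm$, this gives
\begin{equation}\label{wr}
f'-g_\pm f=1/h_\pm,\qquad h_+h_-(g_+-g_-)=2i .
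\end{equation}

Hostler and Pratt \cite{HP,Hos} proved that the outgoing Green's function of $-\Delta-2Z/|x|-\kappa^2$ on $\R^3$ equals
$$
\frac{h_+(u)f'(v)-h_+'(u)f(v)}{4\pi|x-y|},\qquad u,v=\frac{r+r'\pm|x-y|}2,
$$
where $h_+$ and $f$ are taken with $\ell=0$. Put $S_\ell=f_\ell(r)f_\ell(r')$ and let $P_l$ be the Legendre polynomials. Taking imaginary parts in the partial wave expansion of the Green's function, we get
\begin{equation}\label{host}
\K(E;x,y):=\sum_{l\geq0}(2l+1)\frac{S_l}{rr'}P_l(\omega\cdot\omega')=\frac{f_0(u)f_0'(v)-f_0'(u)f_0(v)}{u-v}.
\end{equation}

\subsection{Comparison with the scalar problem}

\begin{lemma}\label{formula}
If $|k|\geq2$ and $\Pi_\pm=\frac12(1\pm A/\gamma_k)$, then
\begin{equation}\label{Mk}
M_k=(\partial_r+A/r+B)\big[S_{\gamma_k}\Pi_++S_{\gamma_k-1}\Pi_-\big]J .
\end{equation}
If $|k|=1$ and $e=(\nu,k+\gamma)^T$, then
\begin{equation}\label{M1}
M_k=\frac{X(r)X(r')^T}{\nn(e)},\qquad X=(\partial_r+\gamma/r+B)f_\gamma\,e .
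\end{equation}
\end{lemma}

\begin{proof}
By \eqref{alg},
$$
(\partial_r-A/r-B)(\partial_r+A/r+B)=\partial_r^2+\kappa^2+\frac{2Z}r-\frac{A(A+1)}{r^2}.
$$
Let $e_\pm$ be real vectors with $Ae_\pm=\pm\gamma_ke_\pm$. Then
$$
X_+=(\partial_r+A/r+B)f_{\gamma_k}e_+\quad\text{and, if }|k|\geq2,\quad X_-=(\partial_r+A/r+B)f_{\gamma_k-1}e_-
$$
solve the radial system and are bounded near $0$. Hence $X_\pm=\theta_\pm Y_k$. Since $\nn(ae+bBe)=(a^2+\kappa^2b^2)\nn(e)$ for any vector $e$, letting $r\to\infty$ gives $\theta_\pm^2=|\nn(e_\pm)|$. The form $\nn$ has the sign of $E$, so \eqref{M1} follows.

For $|k|\geq2$, normalize $e_-^TJe_+=1$. Then $\Pi_+=e_+e_-^TJ$ and $\Pi_-=-e_-e_+^TJ$, so the right-hand side of \eqref{Mk} is
$$
Y_k(r)\big[-\theta_+f_{\gamma_k}(r')e_-+\theta_-f_{\gamma_k-1}(r')e_+\big]^T .
$$
Moreover $\Pi_-X_+=-\nn(e_+)f_{\gamma_k}e_-$ and $\Pi_+X_-=\nn(e_-)f_{\gamma_k-1}e_+$. Dividing by $\theta_\pm$ and adding, we see that the bracket equals $\sgn(E)Y_k(r')$.
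\end{proof}

For every $k\in\Z^*$, define $M_k^0$ by \eqref{Mk} with $A$ replaced by $A_0=\diag(-k,k)$ and $\gamma_k$ by $|k|$, the value of $Z$ being unchanged. Explicitly,
\begin{equation}\label{M0}
M_k^0=\big[J(\partial_r-A_0/r)+m\sigma_3+E\big]\diag(S_{l(k)},S_{l(-k)}).
\end{equation}
The bracket is the radial form of $\D+m\beta+E$. Therefore \eqref{dens} and \eqref{host} yield
\begin{equation}\label{split}
\sgn(E)\,\varrho=\frac1{4\pi^2}(\D_x+m\beta+E)\K+\mathcal R,
\end{equation}
where
$$
\mathcal R=\frac1{\pi rr'}\sum_{k,\tau}\Xi_{k,\tau}(\omega)(M_k-M_k^0)\Xi_{k,\tau}(\omega')^* .
$$
All these series converge locally uniformly for $x,y\neq0$, by Proposition \ref{coul}(i) below.

\section{Proof of Theorem \ref{disp}}\label{secdisp}

A dilation reduces the proof to $N=1$ and $0\leq m<1$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $\nu$.

\subsection{Complex parameters}

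Fix the sign of $E$ and regard $E=\pm\sqrt{m^2+\kappa^2}$, $Z$ and $\eta$ as functions of $\kappa$. The interval $I$ corresponds to a subinterval of
$$
\mathcal J=\{\kappa>0:\ \tfrac14\leq m^2+\kappa^2\leq1\}.
$$
Write $\kappa_0=\re\kappa$. For $R\geq1$ and a small $\eps>0$, to be fixed in Proposition \ref{coul}, let
\begin{gather*}
\Omega_R=\{\kappa:\ \kappa_0\in\mathcal J,\ |\im\kappa|\leq\eps\min(\kappa_0,1/R)\},\\
\mathcal L=[0,1]\cup\{\ell:\ \re\ell\geq\tfrac12,\ |\im\ell|\leq\eps\}.
\end{gather*}
On $\Omega_R$ we have $|\re\eta|\approx1/\kappa_0$ and $|\im\eta|\lesssim\eps/\kappa_0$. So the Gamma factors in \eqref{cl} are regular, and $f$ and $h_\pm$ extend holomorphically to a neighbourhood of $\Omega_R\times\mathcal L$. The identities \eqref{wr} persist there.

Put $a=\re\kappa^2\approx\kappa_0^2$, $z=\re Z$ and $L=\re\ell(\ell+1)\geq0$; note that $|z|\approx1$. Write $Q=Q_1+iQ_2$ for $r>0$. Then
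\begin{equation}\label{Q1}
Q_1=a+\frac{2z}r-\frac L{r^2}=\frac{a(r-r_0)(r+r_-)}{r^2}\qquad\text{with }r_0,r_-\geq0,
\end{equation}
\begin{equation}\label{Q2}
|Q_2|\lesssim\eps\kappa_0\min(\kappa_0,1/R)\Big(1+\frac1r\Big)+\eps\,\frac{\min(L,\sqrt L)}{r^2}.
\end{equation}
The point $r_0$ is the turning point. We introduce
$$
\mu(r)=\kappa_0+(1+r)^{-1/2},\qquad \Lambda(r)=(1+r)\mu(r),
$$
$$
n=\begin{cases}1+\re\ell,&z>0,\\ 1+\re\ell+1/\kappa_0,&z<0.\end{cases}
$$
Thus $\mu$ is the local momentum and $\Lambda$ is the largest classical angular momentum at distance $r$. We have $\mu\leq2$, $\Lambda\geq\max(1,1/\mu)$ and
\begin{equation}\label{growth}
\Big(\frac{1+r'}{1+r}\Big)^{1/2}\leq\frac{\Lambda(r')}{\Lambda(r)}\leq\frac{1+r'}{1+r}\qquad(r\leq r').
\end{equation}
Now $L=ar_0^2+2zr_0$ and $ar_-=ar_0+2z$, and $ar_0\geq2|z|$ when $z<0$. It follows that, for any fixed $c>0$,
\begin{equation}\label{turn}
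\Lambda(r_0)\approx n,\qquad Q_1(r)\approx\mu(r)^2\,\frac{r-r_0}r\quad\text{for }r\geq c(1+r_0).
\end{equation}

\subsection{Uniform estimates for the Coulomb wave functions}

Let
$$
\F_\ell(r)=|f_\ell'(r)|+\Big(1+\frac{1+|\ell|}r\Big)|f_\ell(r)| .
$$
The next result is the counterpart of \cite[Theorem 1.1]{CSZ} for complex parameters, and it is uniform down to the thresholds.

\begin{proposition}\label{coul}
There exist $\eps,c,C_0,C_1>0$ such that the following holds for $R\geq1$, $\kappa\in\Omega_R$, $\ell\in\mathcal L$ and $0<r\leq R$.
\begin{enumerate}
\item[(i)] If $r\leq1$ or $n\geq C_0\Lambda(r)$, then $\F_\ell(r)\lesssim\min(1,r)^{\re\ell}e^{-cn}$.
\item[(ii)] If $r\geq1$, then
$$
\F_\ell(r)^2\lesssim r\big(r^2|Q_1(r)|+\Lambda(r)^{4/3}\big)^{-1/2},\qquad |f_\ell'(r)|^2\lesssim\mu(r).
$$
\item[(iii)] If $\Lambda(r)\geq C_1n$, then $Q_1\approx\mu^2$, $\ \F_\ell^2+|h_\pm|^2\lesssim1/\mu$ and
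\begin{equation}\label{ric}
g_\pm(r)=\pm i\sqrt{Q(r)}+O(1/r).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Until $\eps$ is fixed in Step 4, all constants are uniform for small $\eps$.

\medskip
\emph{Step 1: proof of} (i). We use twice the elementary bound
\begin{equation}\label{prod}
\prod_{i\leq j}\max(1,C\Lambda/i)\leq e^{C\Lambda}.
\end{equation}
We have $f=c_\ell r^{\ell+1}\sum b_ir^i$, with $b_0=1$ and $i(i+2\ell+1)b_i=-2Zb_{i-1}-\kappa^2b_{i-2}$. The numbers $\beta_i=|b_i|(2r)^i$ satisfy $i^2\beta_i\lesssim\Lambda^2\max(\beta_{i-1},\beta_{i-2})$. Hence $\beta_i\leq e^{C\Lambda}$ and $\sum(1+i)|b_i|r^i\lesssim e^{C\Lambda}$.

Let $j=\lfloor\re\ell\rfloor$. By \eqref{cl}, $c_\ell^2/c_{\ell-1}^2=(\ell^2\kappa^2+Z^2)/(\ell(2\ell+1))^2$. Therefore
$$
|c_\ell|(1+r)^j\leq|c_{\ell-j}|\prod_{i\leq j}C\Big(\frac\Lambda i+\frac{\Lambda^2}{i^2}\Big)\leq|c_{\ell-j}|\,e^{-j}e^{C'\Lambda}.
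$$
Stirling's formula and the identity $\Gamma(1+i\eta)\Gamma(1-i\eta)=\pi\eta/\sinh\pi\eta$ give $|c_{\ell-j}|^2\lesssim|e^{2\pi\eta}-1|^{-1}$. This is $O(1)$ if $z>0$, and $O(e^{-c/\kappa_0})$ if $z<0$. Altogether, for all $r>0$,
\begin{equation}\label{crude}
\F_\ell(r)\lesssim\min(1,r)^{\re\ell}\,e^{C\Lambda(r)-2cn},
\end{equation}
which implies (i).

If $r\geq1$ and $n\geq C_0\Lambda(r)$, then (i) implies (ii), because the right-hand sides in (ii) are $\gtrsim1/n$. It remains to prove (ii) when $n\leq C_0\Lambda(r)$, that is, in a range where $1+r_0\lesssim r\leq R$.

\medskip
\emph{Step 2: \eqref{ric} holds for $r\geq T(1+r_0)$, if $T$ is large.} Consider the ray $\zeta=r+\lambda e^{\pm i\pi/4}$, $\lambda\geq0$. On it,
$$
|\ell(\ell+1)\zeta^{-2}|\lesssim T^{-1}\mu(|\zeta|)^2
$$
by \eqref{growth} and \eqref{turn}. If $z>0$, the terms $\kappa^2$ and $2Z/\zeta$ both have argument at most $\pi/4+O(\eps)$ in absolute value. If $z<0$, then $|Z/\zeta|\lesssim a/T$. In both cases
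$$
|Q|\approx\mu(|\zeta|)^2,\qquad|\arg Q|\leq\pi/3,\qquad|Q^{(i)}|\lesssim|Q||\zeta|^{-i}\quad(i=1,2).
$$
Consequently $\re(\pm i\int\sqrt Q\,d\zeta)$ decreases along the ray, and
$$
\mathcal V:=\int|Q^{-1/4}(Q^{-1/4})''|\,|d\zeta|\lesssim\int_r^\infty\frac{d\rho}{\rho\Lambda(\rho)}\lesssim\frac1{\Lambda(r)}\leq T^{-1/2}.
$$
Under these conditions the Liouville-Green theorem \cite[Ch.~6, Theorem 11.1]{Olv} provides a solution $Q^{-1/4}e^{\pm i\int\sqrt Q}(1+\vartheta)$ of \eqref{ode} with $|\vartheta|,|Q^{-1/2}\vartheta'|\leq e^{\mathcal V}-1$. It decays exponentially on the ray, so it is a multiple of $h_\pm$. Its logarithmic derivative at $r$ is $\pm i\sqrt Q+O(1/r+\mu/\Lambda)$. This is \eqref{ric}, with a constant independent of $T$.

\medskip
\emph{Step 3: the shape of $f$.} Assume $1+r_0\lesssim R$. Set
$$
\delta=(1+r_0)\Lambda(r_0)^{-2/3},\qquad r_1=r_0+\delta,\qquad r_*=T(1+r_0),
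$$
and $R'=\max(R,r_*)$. Then $r_1\approx1+r_0$ and $Q_1(r_1)\approx\delta^{-2}$. In this step constants may depend on $T$. For $1+r_0\lesssim r\leq R'$, \eqref{Q2} gives
\begin{equation}\label{Q2b}
|Q_2|\lesssim\eps\Big(\frac{\kappa_0}R+\frac{\Lambda(r_0)}{r^2}\Big)\lesssim\eps\,\frac{\mu(r)}r .
\end{equation}
Let $\A$ be the value of $Q_1^{1/2}|f|^2+Q_1^{-1/2}|f'|^2$ at $r_*$.

\emph{The region $r_1\leq r\leq R'$.} By \eqref{Q1}, $|Q_1^{(i)}|\lesssim Q_1(r-r_0)^{-i}$ and $Q_1(r)(r-r_0)$ is increasing. The latter gives $Q_1(r)(r-r_0)^2\gtrsim(r-r_0)/\delta$. Hence
$$
|Q_1'|\lesssim Q_1^{3/2},\qquad\int_{r_1}^\infty|Q_1^{-1/4}(Q_1^{-1/4})''|\,dr\lesssim1 .
$$
Moreover, by \eqref{growth}, \eqref{turn} and \eqref{Q2b},
$$
\int_{r_1}^{R'}\frac{|Q_2|}{Q_1^{1/2}}\,dr\lesssim\int_{r_1}^{R'}\Big(\frac1R+\frac{\Lambda(r_0)}{r\Lambda(r)}\Big)\Big(\frac r{r-r_0}\Big)^{1/2}dr\lesssim1 .
$$
In the variable $\xi=\int Q_1^{1/2}dr$, the function $\phi=Q_1^{1/4}f$ thus solves $\phi_{\xi\xi}+\phi=\Psi\phi$ with $\int|\Psi|\,d\xi\lesssim1$. Gronwall's lemma yields
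\begin{equation}\label{allowed}
Q_1^{1/2}|f|^2+Q_1^{-1/2}|f'|^2\approx\A\qquad\text{on }[r_1,R'].
\end{equation}
On this interval we also have $r^2Q_1\gtrsim\Lambda(r)^{4/3}$, by \eqref{turn}.

If $r_0\leq1$, then \eqref{crude} gives $\A\lesssim1$ and proves (ii) for $r\leq r_1$, while \eqref{allowed} proves it for $r\geq r_1$. From now on let $r_0\geq1$.

\emph{The region $r_0\leq r\leq r_1$.} Here $|Q|\lesssim\delta^{-2}$, so $|f|^2\lesssim\delta\A$ and $|f'|^2\lesssim\A/\delta$.

\emph{The region $r\leq r_0$.} Here $Q_1\leq0$ and
$$
\re(f'\bar f)(r)=\int_0^r\big(|f'|^2+|Q_1||f|^2\big).
$$
So $|f|$ is increasing, and the integral over $(0,r_0)$ is $\lesssim\A$. Since $|Q_1|$ is decreasing,
$$
|Q_1(r)|^{1/2}|f(r)|^2\leq\int_0^r2|Q_1|^{1/2}|f||f'|\lesssim\A .
$$
We have shown that
\begin{equation}\label{forb}
|f|^2\lesssim\A\min(\delta,|Q_1|^{-1/2})\qquad\text{on }(0,r_1].
\end{equation}

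On $(0,r_0/2]$ we have $|Q_1|\geq(ar_0r+L)/(2r^2)\gtrsim1/r+L/r^2$. Indeed $ar_0\gtrsim1$ if $z<0$, and $L\gtrsim r_0$ if $z>0$. By \eqref{Q2}, $|Q_2|\lesssim\eps|Q_1|$ there. On $[r_0/2,r_*]$, the bounds \eqref{Q2b}, \eqref{allowed} and \eqref{forb} give $|Q_2||f|^2\lesssim\eps\A\,(r_0|r-r_0|)^{-1/2}$. Therefore
\begin{equation}\label{flux}
|\im(f'\bar f)(r_*)|\leq\int_0^{r_*}|Q_2||f|^2\leq C_T\,\eps\A .
\end{equation}

\medskip
\emph{Step 4: normalization.} Let $\lambda=Q_1(r_*)^{1/2}$. By Step 2 and \eqref{Q2}, at $r_*$ we have $|g_\pm\mp i\lambda|\leq C(T^{-1/2}+\eps)\lambda$, with $C$ independent of $T$. By \eqref{flux},
$$
|f'\mp i\lambda f|^2=\lambda\A\mp2\lambda\im(f'\bar f)\geq(1-2C_T\eps)\lambda\A .
$$
We fix $T$ large and then $\eps$ small, so that $|f'-g_\pm f|^2\geq\lambda\A/4$ for both signs. Now \eqref{wr} gives
$$
\lambda\A/4\leq|f'-g_+f|\,|f'-g_-f|=\tfrac12|g_+-g_-|\lesssim\lambda .
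$$
Hence $\A\lesssim1$.

By \eqref{allowed} and \eqref{forb}, $|f|^2$ obeys the first bound in (ii). The bound $|f'|^2\lesssim\mu$ has been obtained for $r\geq r_0$. If $1+r_0\lesssim r\leq r_0$, we use $|Q|\lesssim\mu^2$ on $[r/2,r]$ and $\int_0^{r_0}(|f'|^2+|Q||f|^2)\lesssim1$. They give $\|f'\|\lesssim1$ and $\|f''\|\lesssim\mu$ in $L^2(r/2,r)$, so $|f'(r)|^2\lesssim1/r+\mu\lesssim\mu$. Finally, in the range under consideration $|\ell|\lesssim r$, and the first right-hand side in (ii) is $\gtrsim1/\mu\gtrsim\mu$. This proves (ii).

If $C_1$ is large, the hypothesis of (iii) implies $r\geq T(1+r_0)$. The claims then follow from \eqref{turn}, Step 2, (ii) and the identity $h_\mp=2i(f'-g_\pm f)/(g_+-g_-)$.
\end{proof}

\subsection{An oscillatory integral}

\begin{lemma}\label{osc}
Let $\mathcal I\subset\mathcal J$ be an interval. Let $G$ be holomorphic near $\{\kappa\in\Omega_R:\kappa_0\in\mathcal I\}$, and assume that $|G|\leq\Phi(\kappa_0)$ on this set, where $\Phi:[0,1]\to[0,\infty)$ is nonincreasing. Then
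$$
\Big|\int_{\mathcal I}e^{-itE}G\,dE(\kappa)\Big|\lesssim\frac1{1+|t|}\sum_{0\leq i\leq R}\Phi(i/R).
$$
\end{lemma}

\begin{proof}
We may assume $|t|\geq1$ and, by a limit, that $\mathcal I$ is compact. Cut $\mathcal I$ at the points $i/R$. Replace each piece $[\kappa_1,\kappa_2]$ by the path
$$
|\im\kappa|=\eps\,b(\kappa_0),\qquad b(\kappa_0)=\min(\kappa_0-\kappa_1,\kappa_2-\kappa_0),
$$
on the side where $t\im E\leq0$. This path lies in $\Omega_R$. On it $|\im E|\approx\kappa_0b$ and $|dE|\lesssim\kappa_0\,d\kappa_0$. It remains to note that
$$
\int_{\kappa_1}^{\kappa_2}e^{-c|t|\kappa_0b}\kappa_0\,d\kappa_0\lesssim1/|t| .
$$
On the first half this follows by taking $\kappa_0b$ as a new variable, and on the second half from $\kappa_0\approx\kappa_2$.
\end{proof}

The sum in the lemma is $O(1)$, uniformly in $R$, for the two majorants we need:
\begin{equation}\label{Phi}
\Phi_1=R^{-1}\mu(R)^{-2/3},\qquad\Phi_2=R^{-1/2}\,1_{\{\kappa_0\leq CR^{-1/2}\}}.
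\end{equation}
For the rest of this section we fix $x,y\neq0$ and take $R=1+r+r'$.

\subsection{The remainder}

We extend $M_k$ and $M_k^0$ to $\Omega_R$ by \eqref{Mk}, \eqref{M1} and \eqref{M0}. Both entries of $e$ are nonzero and $|\re E|\geq m$, so $|\nn(e)|\gtrsim1$ on $\Omega_R$.

\begin{proposition}\label{rem}
For $\kappa\in\Omega_R$ we have $|\mathcal R|\lesssim w(x)w(y)\,\Phi_1(\kappa_0)$.
\end{proposition}

\begin{proof}
Let $\sigma=\min(1-\gamma,\frac12)$ and define
\begin{gather*}
\E_0=\F_\gamma+|f_0|+|f_0'-f_0/r|,\\
\E_j=\sup\{\F_\ell:\ |\re\ell-j|\leq\sigma,\ |\im\ell|\leq\eps\}\qquad(j\geq1).
\end{gather*}
We first claim that
\begin{equation}\label{gain}
|M_k-M_k^0|\lesssim\frac1{|k|}\sum_{j=|k|-1}^{|k|}\E_j(r)\E_j(r').
\end{equation}
For $|k|=1$, both $M_k$ and $M_k^0$ satisfy this bound. For $|k|\geq2$ we compare the terms of \eqref{Mk}. Replacing $A$ by $A_0$ in $A/r$ costs $O(1/r)$, whereas $\F_\ell$ controls $|k||f_\ell|/r$. The projections $\Pi_\pm$ change by $O(1/|k|)$. Finally
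$$
0\leq|k|-\gamma_k\leq\min(1/|k|,\,2-\gamma_2),\qquad2-\gamma_2<\sigma,
$$
so the change of order is handled by Cauchy's estimate for $\partial_\ell$. This proves \eqref{gain}.

The factor $1/|k|$ compensates the bound $\sum_\tau|\Xi_{k,\tau}(\omega)||\Xi_{k,\tau}(\omega')|\lesssim|k|$. So it suffices to show that
\begin{equation}\label{goal}
\sum_{j\geq0}\E_j(r)\E_j(r')\lesssim(r+r^\gamma)(r'+r'^\gamma)\,R^{-1}\mu(R)^{-2/3}.
\end{equation}
Let $n_j$ be the value of $n$ for $\ell=j$. For $r\leq1$, Proposition \ref{coul}(i) gives
\begin{equation}\label{small}
\E_j(r)\lesssim r^\gamma e^{-cn_j}.
\end{equation}
Here we used $1-\sigma\geq\gamma$ and, for $j=0$, the identity $(rf_0'-f_0)'=-rQf_0$.

For $r\geq1$ we claim that
\begin{equation}\label{sums}
\sum_j\E_j(r)^2\lesssim r\mu(r)^{-1/3},\qquad\sum_j\E_j(r)\lesssim r .
\end{equation}
The indices $j\geq C\Lambda(r)$ contribute $O(1)$, by (i). For the others, put $W=ar^2+2zr$. Then $r^2Q_1=W-j^2+O(\Lambda)$, and (ii) gives
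$$
\E_j(r)^2\lesssim r\big(|W-j^2|+\Lambda^{4/3}\big)^{-1/2}.
$$
If $W\geq c\Lambda^2$, the sum over $j\lesssim\Lambda$ is at most $Cr\Lambda^{-1/2}\sum(|\sqrt W-j|+1)^{-1/2}\lesssim r$. If $W<c\Lambda^2$ with $c$ small, then $ar\lesssim1$. In that case $\Lambda\approx1/\mu$, and the sum is $\lesssim r\Lambda^{1/3}$. This proves the first bound in \eqref{sums}. The second follows by the Cauchy-Schwarz inequality, since $\Lambda\mu^{-1/3}\lesssim r$.

To prove \eqref{goal}, assume $r\leq r'$ and let $C_2$ be a large constant. If $r'\leq C_2(1+r)$, we use \eqref{small}, \eqref{sums} and the Cauchy-Schwarz inequality.

Suppose now $r'>C_2(1+r)$, so that $R\approx r'$. If $2C_1n_j\leq\Lambda(r')$, then $\E_j(r')\lesssim\mu(R)^{-1/2}$ by (iii). These indices contribute $O\big((r+r^\gamma)\mu(R)^{-1/2}\big)$. For the other indices, \eqref{growth} gives $n_j\geq2C_0\Lambda(r)$. Hence $\E_j(r)\lesssim\min(1,r)^\gamma e^{-cn_j}$, while $\E_j(r')^2\lesssim r'\lesssim n_j^2$. They contribute $O(\min(1,r)^\gamma)$, and \eqref{goal} follows.
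\end{proof}

By Lemma \ref{osc}, the contribution of $\mathcal R$ to the kernel satisfies \eqref{dispest}.

\subsection{The main term}

\begin{proposition}\label{main}
For $j=0,1,2$, the functions
$$
V_j=\int_Ie^{-itE}E^j\,\K(E;x,y)\,dE
$$
satisfy $|V_j|\lesssim(1+|t|)^{-1}$.
\end{proposition}

\begin{proof}
We use \eqref{host}, with $\ell=0$ and $f=f_0$. By continuity we may assume $d:=u-v=|x-y|>0$. Note that $0\leq v\leq u\leq R\leq2(1+u)$ and $n\lesssim1/\kappa_0$.

For $\kappa\in\Omega_R$ and $0\leq\rho\leq R$ we have
\begin{equation}\label{f0}
|f'(\rho)|^2\lesssim\mu(\rho),\qquad|f(\rho)|^2\lesssim\mu(\rho)^{-4/3}.
\end{equation}
Indeed, either Proposition \ref{coul}(iii) applies, or $\kappa_0\Lambda(\rho)\lesssim1$. In the second case $\Lambda\approx1/\mu\approx(1+\rho)^{1/2}$, and we use (i) and (ii). By \eqref{ode}, we also have
\begin{equation}\label{mean}
\K=\frac1d\int_v^u\big(f'(\rho)f'(b)+Q(\rho)f(\rho)f(b)\big)\,d\rho\qquad\text{for }b=u\text{ and for }b=v .
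\end{equation}

\emph{Case 1: $u\leq2$ or $v\leq u/2$.} If $u\leq2$, then $|f(\rho)|\lesssim\rho$, and \eqref{mean} gives $|\K|\lesssim1\approx\Phi_1$. If $u>2$ and $v\leq u/2$, then $d\approx R$, and \eqref{f0} gives $|\K|\lesssim\Phi_1$. Lemma \ref{osc} concludes.

In the remaining cases $u>2$ and $v>u/2$, so $\rho\approx R$ on $[v,u]$. We split the integral at $\kappa=C_3R^{-1/2}$, with $C_3$ large.

\emph{Case 2: $\kappa_0\leq C_3R^{-1/2}$.} On $[v,u]$ we have
$$
|Q_1|\lesssim R^{-1},\quad|Q_2|\lesssim R^{-3/2},\quad|f'|^2\lesssim R^{-1/2},\quad|f|^2\lesssim\min(|Q_1|^{-1/2},R^{2/3}).
$$
Since $Q_1=a+2z/\rho$ is monotone, $|Q_1|$ is maximal at an endpoint $b$. With this choice,
$$
|Q_1(\rho)f(\rho)f(b)|\lesssim|Q_1(b)|^{1/2}\lesssim R^{-1/2}.
$$
So \eqref{mean} gives $|\K|\lesssim\Phi_2$, and Lemma \ref{osc} concludes again.

\emph{Case 3: $\kappa_0\geq C_3R^{-1/2}$.} Now Proposition \ref{coul}(iii) applies on all of $[v,u]$. Let $\Theta=\int_v^u\sqrt Q\,d\rho$. By \eqref{Q2b}, $|\im\Theta|\lesssim1$. By \eqref{ric},
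$$
\frac{h_\pm(u)}{h_\pm(v)}=e^{\pm i\Theta}+O(d/R),\qquad|g_\pm'|=|Q+g_\pm^2|\lesssim\mu/R .
$$
Substituting $f=(h_+-h_-)/2i$ in \eqref{host}, we find
$$
d\,\K=-\frac14\sum_{\iota,\iota'=\pm}\iota\iota'\,h_\iota(u)h_{\iota'}(v)\big(g_{\iota'}(v)-g_\iota(u)\big).
$$
Since $|h_\pm|^2\lesssim1/\mu$, the terms with $\iota=\iota'$ are $O(d/R)$. In the other two terms we replace $g_\iota(u)$ by $g_\iota(v)$, with the same error, and use \eqref{wr}. They become $-\frac{i\iota}2h_\iota(u)/h_\iota(v)+O(d/R)$. Therefore
$$
\K=\frac{\sin\Theta}d+O(1/R).
$$
The error is holomorphic and is $O(\Phi_1)$, so Lemma \ref{osc} applies to it. For real $\kappa$ we have $|\sqrt Q|\lesssim1$ and $|\partial_\kappa\sqrt Q|\lesssim\kappa/\mu\lesssim1$. Hence $E^j\sin\Theta/d$ and its $\kappa$-derivative are bounded. One integration by parts in $E$ finishes the proof.
\end{proof}

In view of \eqref{split}, it remains to bound $\nabla_xV_0$. For $x\neq0$ the function $\K$ solves $(-\Delta_x-2Z/|x|-\kappa^2)\K=0$. Hence
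$$
(1-\Delta_x)V_0=(1-m^2)V_0+V_2+\frac{2\nu}{|x|}V_1 .
$$
Since $V_0$ is bounded, this holds in the sense of distributions on all of $\R^3$. Inverting $1-\Delta$ and using Proposition \ref{main}, we get
$$
|\nabla_xV_0|\lesssim\frac1{1+|t|}\int_{\R^3}\frac{e^{-|x-x'|/2}}{|x-x'|^2}\Big(1+\frac1{|x'|}\Big)dx'\lesssim\frac{\log(2+1/|x|)}{1+|t|}.
$$
As $\gamma<1$, the logarithm is $\lesssim w(x)$. This completes the proof of Theorem \ref{disp}. \qed

\section{Strichartz estimates}\label{secstr}

In this section constants may also depend on $p$ and $q$. For $N\in2^\Z$ let $\mathbf P_N=1_{\{N/2<|E|\leq N\}}(H)P_c$. We write $\|\cdot\|_{p,q}$ for either of the norms in \eqref{strest} and \eqref{avgest}. The case $(p,q)=(\infty,2)$ is the conservation of the $L^2$ norm, and we leave it aside.

\subsection{Reduction to unit frequency}

\begin{lemma}\label{sob}
For $0\leq s<3/2$ we have $\||H|^su\|_{L^2}\lesssim\|(m+|\nabla|)^su\|_{L^2}$.
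\end{lemma}

\begin{proof}
The case $s=1$ is Hardy's inequality, and interpolation gives $0\leq s\leq1$. For $1<s<3/2$ we apply the case $s-1$ to $Hu$. The only term to check is $u/|x|$. By the fractional Hardy inequality and its dual,
$$
\Big\|\frac u{|x|}\Big\|_{\dot H^{s-1}}\lesssim\Big\||x|^{2-s}\nabla\frac u{|x|}\Big\|_{L^2}\lesssim\||x|^{1-s}\nabla u\|_{L^2}+\||x|^{-s}u\|_{L^2}\lesssim\|u\|_{\dot H^s}.\qedhere
$$
\end{proof}

We claim that the sufficiency parts of Theorems \ref{str} and \ref{avg} follow from
\begin{equation}\label{unit}
\|e^{-itH}\mathbf P_1u_0\|_{p,q}\lesssim\|u_0\|_{L^2},
\end{equation}
provided this holds in the whole range of exponents, and uniformly in $m$ in the case of Theorem \ref{str}.

Indeed, set $u_N=e^{-itH}\mathbf P_Nu_0$ and $a_N=N^s\|\mathbf P_Nu_0\|_{L^2}$. By scaling, $\|u_N\|_{p,q}\lesssim a_N$. The point $(\frac1p,\frac1q)$ is the midpoint of two points $(\frac1{p_\pm},\frac1{q_\pm})$ of the same range whose regularities are $s\pm\theta$, with $\theta>0$. For Theorem \ref{str} we take them on the line through $(0,\frac12)$, and for Theorem \ref{avg} we keep $p$ fixed. Since $p,q\geq2$, the triangle and H\"older inequalities give
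\begin{align*}
\Big\|\sum_Nu_N\Big\|_{p,q}^2&\leq2\sum_{N\leq N'}\|u_N\|_{p_+,q_+}\|u_{N'}\|_{p_-,q_-}\\
&\lesssim\sum_{N\leq N'}\Big(\frac N{N'}\Big)^\theta a_Na_{N'}\lesssim\||H|^su_0\|_{L^2}^2 .
\end{align*}
Lemma \ref{sob} then proves the claim.

\subsection{Proof of Theorem \ref{str}: sufficiency}

Assume \eqref{range}. In particular $q<\infty$ and $p>2$.

The operators $\mathcal U(t)=1_{\{|x|\geq1\}}e^{-itH}\mathbf P_1$ are contractions on $L^2$. By Theorem \ref{disp},
$$
\|\mathcal U(t)\mathcal U(t')^*\|_{L^1\to L^\infty}\lesssim(1+|t-t'|)^{-1}.
$$
By \cite[Theorem 1.2]{KT}, these two properties imply that $\mathcal U$ maps $L^2$ to $L^p_tL^q_x$ whenever $\frac1p+\frac1q\leq\frac12$ and $(p,q)\neq(2,\infty)$.

On the unit ball $\mathbb B$ we have $w\in L^q(\mathbb B)$, because $q<q_\nu$. So Theorem \ref{disp} gives
$$
\|e^{-itH}\mathbf P_1\|_{L^{q'}(\mathbb B)\to L^q(\mathbb B)}\lesssim(1+|t|)^{-1}.
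$$
The right-hand side belongs to $L^{p/2}(\R)$. Young's inequality and the $TT^*$ argument give the bound in $L^p_tL^q(\mathbb B)$, and \eqref{unit} is proved.

\subsection{Proof of Theorem \ref{avg}: sufficiency}

We follow the radial decomposition of \cite{CSZ,Dan}. Let $m=0$ and $\frac12\leq|E|\leq1$, so that $\mu\approx1$. We use Lemma \ref{formula} with $r=r'$, Proposition \ref{coul} and the bound $|Y_k'|\lesssim(1+|k|/r)|Y_k|$. Uniformly in $k$ and $E$, they give
\begin{equation}\label{Yk}
|Y_k|+r|Y_k'|\lesssim r^\gamma\quad(r\leq1),\qquad\int_\rho^{2\rho}\big(|Y_k|^2+|Y_k'|^2\big)dr\lesssim\rho\quad(\rho\geq1).
\end{equation}
For the second bound, note that $\F_\ell^2\lesssim1+(r/|r-r_0|)^{1/2}$ by \eqref{turn}. Compare \cite[Proposition 4.1]{CSZ}.

Let $\|u_0\|_{L^2}=1$ and $u=e^{-itH}\mathbf P_1u_0$. The radial components of $u$ are
$$
U_{k,\tau}(t,r)=\pi^{-1/2}\int_{1/2<|E|\leq1}e^{-itE}\,Y_k(E,r)\,\widehat U_{k,\tau}(0,E)\,dE .
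$$
We regard $U=(U_{k,\tau})$ as an $\ell^2$-valued function, so that $\|u(t,r\,\cdot)\|_{L^2_\omega}=|U(t,r)|/r$.

Let $\rho\geq1$. Plancherel's theorem in $t$ and \eqref{Yk} give $\|U\|_{L^2_tH^1(\rho,2\rho)}\lesssim\rho^{1/2}$. Ellipticity of $\D$ gives $\|U(t)\|_{H^1(1,\infty)}\lesssim\|u\|_{L^2}+\|Hu\|_{L^2}\lesssim1$. Hence $\|U\|_{L^p_tL^q(\rho,2\rho)}\lesssim\rho^{1/p}$.

Let $\rho\leq\frac12$. We start from
$$
\sup_{(\rho,2\rho)}|U|^2\lesssim\rho^{-1}\int_\rho^{2\rho}\big(|U|^2+r^2|U'|^2\big)\,dr
$$
and use \eqref{Yk}, with Plancherel's theorem for $p=2$ and the Cauchy-Schwarz inequality in $E$ for $p=\infty$. This gives $\|U\|_{L^p_tL^\infty(\rho,2\rho)}\lesssim\rho^\gamma$ for $2\leq p\leq\infty$.

Altogether,
$$
\|1_{\{\rho<|x|<2\rho\}}u\|_{L^p_tL^q_{r^2dr}L^2_\omega}\lesssim\begin{cases}\rho^{\gamma-1+3/q},&\rho\leq\frac12,\\ \rho^{1/p+2/q-1},&\rho\geq1.\end{cases}
$$
This is summable over $\rho\in2^\Z$ when $q<q_\nu$ and $\frac1p+\frac2q<1$, which proves \eqref{unit}.

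\subsection{Optimality}\label{opt}

Choose $u_0\in C_c^\infty(\R^3\setminus\{0\})$ in a single partial wave with $k=1$, and $\chi\in C_c^\infty((m,\infty))$, such that $\varphi=\chi\widehat U_0\not\equiv0$. The function $\tilde u=e^{-itH}\chi(H)u_0$ is the convolution in time of $e^{-itH}P_cu_0$ with a Schwartz function. So \eqref{strest} or \eqref{avgest} implies $\tilde u\in L^p_tL^q_{r^2dr}L^2_\omega$. The radial part of $\tilde u$ is
$$
\widetilde U(t,r)=\pi^{-1/2}\int e^{-itE}\,Y_1(E,r)\,\varphi(E)\,dE .
$$

\emph{The condition $q<q_\nu$.} By \eqref{M1}, $Y_1=r^\gamma(b(E)e+O(r))$ as $r\to0$, where $b$ is smooth and does not vanish. Hence $|\widetilde U|\approx r^\gamma$ near $r=0$, for $t$ in a nonempty open set. This forces $(1-\gamma)q<3$ in both theorems. It also shows that the weight in \eqref{dispest} cannot be made less singular.

\emph{The condition $\frac1p+\frac2q<1$.} Let $m=0$. As $r\to\infty$ we have $Y_1=\re\big(b_1(E)r^{i\nu}e^{iEr}\big)+O(1/r)$, with $b_1$ smooth and nonvanishing. Therefore
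$$
\widetilde U=r^{i\nu}\psi_1(t-r)+r^{-i\nu}\psi_2(t+r)+O(1/r),
$$
where $\psi_1\neq0$ and $\psi_2$ are Schwartz functions. For large $t$ this gives $\|\tilde u(t)\|_{L^q_{r^2dr}L^2_\omega}\gtrsim t^{2/q-1}$. If $p<\infty$, we must then have $\frac1p+\frac2q<1$. If $p=\infty$, this inequality fails only for $q=2$. Theorem \ref{avg} is proved.

\emph{The condition $\frac1p+\frac1q\leq\frac12$.} By dilation and translation, \eqref{strest} holds with the same constant for the operators
$$
H_j=\D+\frac mj\beta-\frac\nu{|x-x_j|},\qquad|x_j|\to\infty,
$$
with $m/j$ in place of $m$. They converge to $\D$ on its core $C_c^\infty(\R^3)$, hence in the strong resolvent sense. Since $0$ is not an eigenvalue of $\D$, we get $e^{-itH_j}P_c(H_j)\to e^{-it\D}$ strongly. By Fatou's lemma, $e^{-it\D}$ maps $\dot H^s$ to $L^p_tL^q_x$. Knapp's example for the wave equation (see \cite{KT}) then forces $\frac1p+\frac1q\leq\frac12$. Theorem \ref{str} is proved.

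\emph{The decay rate.} We finally justify Remark \ref{remsharp}. If $m=0$, the same limit transfers any bound on the kernel of $e^{-itH}\chi(H)$ for $|x|,|y|\geq1$ to the free flow, whose decay is exactly $|t|^{-1}$.

If $m>0$, consider the threshold $E_*=\sgn(\nu)m$, at which $Z>0$. By \eqref{cl} and Stirling's formula, $c_\gamma$ has a nonzero limit as $\kappa\to0$. By \eqref{M1}, for small $r$ the function $1_{\{|E|>m\}}|Y_1(E,r)|^2$ therefore has a jump at $E_*$. The Fourier transform of an integrable function with a jump is not $o(1/|t|)$. Projecting on the partial wave $k=1$, we conclude that if $\chi(E_*)\neq0$, the kernel of $e^{-itH}\chi(H)P_c$ cannot be $o(1/|t|)$ for all fixed $x,y$.

\begin{thebibliography}{99}

\bibitem{CDYZ1} F. Cacciafesta, P. D'Ancona, Z. Yin and J. Zhang. Dispersive estimates for Dirac equations in Aharonov-Bohm magnetic fields: massless case. arXiv:2407.12369.

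\bibitem{CDYZ2} F. Cacciafesta, P. D'Ancona, Z. Yin and J. Zhang. Dispersive estimates for Dirac equations in Aharonov-Bohm magnetic fields: massive case. arXiv:2611.07445.

\bibitem{CDS} F. Cacciafesta, E. Danesi and \'E. S\'er\'e. Generalized Strichartz estimates for the massive Dirac equation with critical potentials. arXiv:2510.23283.

\bibitem{CS} F. Cacciafesta and \'E. S\'er\'e. Local smoothing estimates for the massless Dirac-Coulomb equation in 2 and 3 dimensions. \emph{J. Funct. Anal.} 271, 2339--2358 (2016).

\bibitem{CSZ} F. Cacciafesta, \'E. S\'er\'e and J. Zhang. Asymptotic estimates for the wave functions of the Dirac-Coulomb operator and applications. arXiv:2101.07185.

\bibitem{DF} P. D'Ancona and L. Fanelli. Strichartz and smoothing estimates for dispersive equations with magnetic potentials. \emph{Comm. Partial Differential Equations} 33, 1082--1112 (2008).

\bibitem{Dan} E. Danesi. Strichartz estimates for the 2D and 3D massless Dirac-Coulomb equations and applications. \emph{J. Funct. Anal.} 286, 110251 (2024).

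\bibitem{EGG} M. B. Erdo\u{g}an, M. Goldberg and W. R. Green. Limiting absorption principle and Strichartz estimates for Dirac operators in two and higher dimensions. \emph{Comm. Math. Phys.} 367, 241--263 (2019).

\bibitem{ELS} M. J. Esteban, M. Lewin and \'E. S\'er\'e. Domains for Dirac-Coulomb min-max levels. \emph{Rev. Mat. Iberoam.} 35, 877--924 (2019).

\bibitem{FFFP} L. Fanelli, V. Felli, M. A. Fontelos and A. Primo. Time decay of scaling critical electromagnetic Schr\"odinger flows. \emph{Comm. Math. Phys.} 324, 1033--1067 (2013).

\bibitem{GJZ} X. Gao, Q. Jia and J. Zhang. Sharp dispersive estimates for the Schr\"odinger equation with an attractive Coulomb potential. arXiv:2609.13639.

\bibitem{Hos} L. Hostler. Coulomb Green's functions and the Furry approximation. \emph{J. Math. Phys.} 5, 591--611 (1964).

\bibitem{HP} L. Hostler and R. H. Pratt. Coulomb Green's function in closed form. \emph{Phys. Rev. Lett.} 10, 469--470 (1963).

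\bibitem{KT} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120, 955--980 (1998).

\bibitem{LL} V. B. Berestetskii, E. M. Lifshitz and L. P. Pitaevskii. \emph{Relativistic Quantum Theory}. Pergamon Press (1971).

\bibitem{MG} P. C. Martin and R. J. Glauber. Relativistic theory of radiative orbital electron capture. \emph{Phys. Rev.} 109, 1307--1325 (1958).

\bibitem{Olv} F. W. J. Olver. \emph{Asymptotics and Special Functions}. Academic Press (1974).

\bibitem{NIST} F. W. J. Olver et al. (eds.). \emph{NIST Handbook of Mathematical Functions}. Cambridge University Press (2010).

\bibitem{Th} B. Thaller. \emph{The Dirac Equation}. Springer-Verlag (1992).

\bibitem{VGT} B. L. Voronov, D. M. Gitman and I. V. Tyutin. The Dirac Hamiltonian with a superstrong Coulomb field. \emph{Theoret. and Math. Phys.} 150, 34--72 (2007).

\end{thebibliography}
\end{document}
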